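\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\gh}{\mathfrak g}
\newcommand{\Gr}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Ising Interfaces and Random Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the critical planar Ising model with a plus arc, a minus arc, and a third boundary arc carrying a quenched magnetic field with independent fair signs. We prove that the interface converges to dipolar SLE$(3)$, in every Jordan domain and whatever the strength of the field. Boundary spins chosen by coin tossing are a special case, and the case of zero field is the theorem of Hongler and Kyt\"ol\"a. Away from the arc, the random boundary condition becomes indistinguishable from the free one. This establishes the marginal irrelevance predicted for weak disorder by Cardy and by Igl\'oi, Turban and Berche.
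\end{abstract}

\maketitle

\section{Ising model and boundary disorder}

The interfaces of the critical planar Ising model are well understood when the boundary consists of plus, minus and free arcs. Thanks to the observables of Smirnov \cite{Sm} and of Chelkak and Smirnov \cite{CS}, the interface between a plus arc and a minus arc is known to converge to chordal SLE$(3)$ \cite{CDHKS}. Hongler and Kyt\"ol\"a \cite{HK} added a free arc and obtained dipolar SLE$(3)$, as conjectured in \cite{BBH}. Izyurov then treated any finite number of arcs \cite{Iz1} and multiply connected domains \cite{Iz2}. The theorem of \cite{HK} also led to the conformal invariance of free crossing probabilities \cite{BDH} and to the convergence of Ising loops to CLE$(3)$ \cite{BH}. In all these works the boundary condition is constant on macroscopic arcs.

Suppose instead that the boundary spins of an arc are chosen by coin tossing and then frozen. A spin on a free boundary has scaling dimension $1/2$. A block of $L$ random signs therefore couples to the bulk with strength $L^{1/2}\cdot L^{-1/2}$, and power counting does not tell whether the disorder survives. In 1991, Cardy \cite{Ca} and Igl\'oi, Turban and Berche \cite{ITB} predicted, using replicas and perturbative renormalization, that a weak random boundary field is \emph{marginally irrelevant}: its effective variance at scale $L$ should decay like $1/\log L$. Simulations support this \cite{PBTI}. We know of no earlier proof, even for weak fields.

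The rigorous results on disorder that we know of concern other regimes. At low temperature, random boundary conditions select one of the two pure phases, chaotically in the volume \cite{ENS}. Interfaces in a random bulk field are studied in \cite{HPX}, and the preprint \cite{OA} obtains quenched convergence to chordal SLE$(3)$ for sufficiently weak bond disorder.

We extend the theorem of Hongler and Kyt\"ol\"a to symmetric random boundary fields of any strength. Besides their theorem, the main inputs are:
\begin{itemize}
\item the correlation inequality of Ding, Song and Sun \cite{DSS};
\item Smirnov's discrete primitive of the square of a fermionic observable \cite{Sm,CS}, in the spin--disorder formalism of Kadanoff and Ceva \cite{KC,Ch};
\item the Pfaffian formula for boundary spin correlations \cite{GBK};
\item crossing estimates for the FK-Ising model \cite{DHN} and the spin crossing formula \cite{Iz1,PW}.
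\end{itemize}

\section{Main result}

\subsection{Statement of the main theorem}

A random field $h=(h_z)$ with values in $[-\infty,\infty]$ is called \emph{symmetric} if its law is unchanged when any one coordinate changes sign. Thus the magnitudes $|h_z|$ are arbitrary, and given them the signs are independent and fair. We write $\E$ for the expectation over $h$.

\begin{thm}\label{thm:main}
Let $(D_\delta,r_\delta,\ell_\delta,b_\delta)$ be discrete domains converging to a Jordan domain $(D,r,\ell,b)$ with three distinct marked boundary points. Consider the critical Ising model in $D_\delta$ with boundary conditions $-$ on $[\ell_\delta,b_\delta]$, $+$ on $[b_\delta,r_\delta]$ and free on $[r_\delta,\ell_\delta]$. Add a symmetric random field $h$ along $[r_\delta,\ell_\delta]$, whose law may depend on $\delta$ in any way.

Let $\mathsf P^h_\delta$ be the law, given $h$, of the whole interface from $b_\delta$ to $[r_\delta,\ell_\delta]$, and let $\mathsf P$ be the law of dipolar SLE$(3)$ in $(D,r,\ell,b)$. Then, in the L\'evy--Prokhorov distance,
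\[
\E\big[\mathrm d(\mathsf P^h_\delta,\mathsf P)\big]\underset{\delta\to0}{\longrightarrow}0 .
\]
\end{thm}

\begin{rem}
The case $h=0$ is \cite[Theorem 1]{HK}. Other cases are an independent fair spin $\pm1$ on each edge of $[r_\delta,\ell_\delta]$, and independent centered Gaussian fields of any variance. Since the approximating domains and the laws are arbitrary, the convergence is uniform over all symmetric laws and locally uniform in the domain. Some assumption on the signs is needed, since a constant field can reproduce the $+$ boundary condition. We do not treat asymmetric laws.
\end{rem}

\begin{rem}
We claim no rate in Theorem \ref{thm:main}. We do prove that the magnetization induced by the field on a distant wired arc has variance $O(1/\log(1/\delta))$, the predicted order (Proposition \ref{prop:log}). As a bound over all symmetric laws this is optimal. For a fixed two-valued law our lower bound is a larger power of $1/\log(1/\delta)$, so the exact order in that case remains open (Appendix B).
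\end{rem}

\subsection{Graph and domain}

A \emph{discrete domain} $D_\delta$ is a union of squares of $\delta\mathbb Z^2$ bounded by a simple closed curve. Its squares are called \emph{sites}. They form a graph $\Lambda$, two sites being adjacent if they share a side. A site is \emph{along} an arc if one of its sides belongs to that arc, and a field is along an arc if it vanishes at all other sites. The counterclockwise boundary arc from $x$ to $x'$ is $[x,x']$.

\subsection{Ising model}

On a finite graph with couplings $J_e\ge0$ and field $g$, a configuration $\sigma$ has weight $\exp(\sum_{e=zz'}J_e\sigma_z\sigma_{z'}+\sum_z g_z\sigma_z)$. Brackets denote expectations and $\av{\cdot\,;\cdot}$ denotes covariance. Infinite fields and couplings are understood as limits. We write $\mu_g$ for the measure on $\Lambda$ with all couplings equal to $\beta=\frac12\log(1+\sqrt2)$. The boundary condition $\pm$ on an edge of $\partial D_\delta$ adds $\pm\beta$ to the field of the adjacent site.

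We use the FKG and Griffiths inequalities and the Edwards--Sokal coupling with the FK-Ising model \cite{Gr}. We also use that, for all couplings $J_e\geq0$ and every field $g$,
\begin{equation}\label{eq:dss}
0\le\av{\sigma_z;\sigma_{z'}}_g\le\av{\sigma_z\sigma_{z'}}_0 .
\end{equation}
The upper bound is \cite[Corollary 1.3]{DSS}.

\subsection{Interface and dipolar SLE}

The interface $\gamma_\delta$ starts at $b_\delta$ and follows edges of $\delta\mathbb Z^2$ with $-$ on its left and $+$ on its right. It turns left when it has a choice, and stops at its first visit to $[r_\delta,\ell_\delta]$. Its initial segment $\gamma^\epsilon_\delta$ stops on coming within $\epsilon$ of that arc.

Dipolar SLE$(3)$ in the strip $\{0<\operatorname{Im}z<\pi\}$ is the curve generating the Loewner chain $\partial_tg_t=\coth((g_t-\sqrt3B_t)/2)$, where $B$ is a Brownian motion. It is carried to $D$ by the conformal map sending $(+\infty,-\infty,0)$ to $(r,\ell,b)$.

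\subsection{Convergence}\label{sub:conv}

Curves are compared in the uniform distance up to reparametrization, and $\mathrm d$ is the associated L\'evy--Prokhorov distance. Domains converge if their boundary curves and marked points do. By Rad\'o's theorem \cite{Po} there are then homeomorphisms $\overline D\to\overline{D_\delta}$ converging uniformly to the identity. Hence each boundary arc or crosscut of $D$ is a uniform limit of boundary arcs or lattice crosscuts of $D_\delta$. We use the same letter for an arc and its approximations.

\subsection{Features of the proof}

\begin{itemize}
\item There is no expansion in the strength of the disorder. Reversing the field on the first $k$ edges of the arc preserves its law, and is also the insertion of a disorder operator.
\item As $k$ runs along the arc, the magnetization $u_k$ of a distant spin goes from $u_0$ to $-u_0$. Smirnov's function bounds the mean $H^{1/2}$ energy of $k\mapsto u_k$. Every Fourier--Walsh component of this path has a jump, and a jump costs $\log(1/\delta)$. Hence $u_0$ is small.
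\item By planarity, two such magnetizations control the whole effect of the field.
\end{itemize}

\subsection{Structure of the paper}

Section \ref{sec:main} reduces Theorem \ref{thm:main} to a key theorem, which compares random and free boundary conditions. Section \ref{sec:key} derives the key theorem from three propositions, proved in Sections \ref{sec:mix}, \ref{sec:log} and \ref{sec:planar}. Appendix A controls the end of the interface, and Appendix B contains the lower bounds.

\section{Proof of the main result}\label{sec:main}

\subsection{Comparison with free boundary conditions}

The key theorem concerns the whole spin configuration, and allows any boundary condition on the complementary arc.

\begin{thm}\label{thm:key}
Let $(D_\delta,r_\delta,\ell_\delta)$ converge to a Jordan domain $(D,r,\ell)$ with $r\neq\ell$. For each $\delta$, let $h$ be a symmetric random field along $[r_\delta,\ell_\delta]$ and $g$ a deterministic real field along $[\ell_\delta,r_\delta]$. Fix $\epsilon>0$, and let $F$ be the set of sites at distance at least $\epsilon$ from $[r_\delta,\ell_\delta]$. Then
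\[
\max_{\xi\in\{\pm1\}^F}\left|\frac{\mu_{g+h}(\sigma_F=\xi)}{\mu_g(\sigma_F=\xi)}-1\right|\underset{\delta\to0}{\longrightarrow}0\qquad\text{in probability.}
\]
\end{thm}

\begin{rem}
By conditioning on the field outside one arc at a time, the theorem extends to a symmetric field on several arcs, or on the whole boundary.
\end{rem}

\subsection{End of the interface}

The next lemma, proved in Appendix A, involves no disorder.

\begin{lem}\label{lem:end}
In the setting of Theorem \ref{thm:main}, for every $\alpha>0$,
\[
\lim_{\epsilon\to0}\limsup_{\delta\to0}\ \sup_h\ \mathsf P^h_\delta\big(\text{the part of $\gamma_\delta$ after $\gamma_\delta^\epsilon$ has diameter}>\alpha\big)=0,
\]
where the supremum is over all fields along $[r_\delta,\ell_\delta]$.
\end{lem}

\subsection{Identification of the scaling limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathsf P_\delta^{h,\epsilon}$ be the law of $\gamma_\delta^\epsilon$ given $h$. Then
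\[
\mathrm d(\mathsf P^h_\delta,\mathsf P)\le \mathrm d(\mathsf P^h_\delta,\mathsf P^{h,\epsilon}_\delta)+\|\mathsf P^{h,\epsilon}_\delta-\mathsf P^{0,\epsilon}_\delta\|_{\mathrm{TV}}+\mathrm d(\mathsf P^{0,\epsilon}_\delta,\mathsf P).
\]
Take expectations, and let $\delta\to0$ and then $\epsilon\to0$. The first term vanishes by Lemma \ref{lem:end}. The second vanishes by Theorem \ref{thm:key}, because $\gamma^\epsilon_\delta$ depends only on spins at distance at least $\epsilon/2$ from the arc. The vanishing of the third is the statement of \cite[Theorem 1]{HK}.
\end{proof}

\section{Proof of the key theorem}\label{sec:key}

\subsection{Three ingredients}

\subsubsection{Mixing in an arbitrary field}

For disjoint $A,B\subset\Lambda$, consider the critical FK-Ising model on $\Lambda$ with all of $A\cup B$ wired together. Let $\vartheta(A,B)$ be the probability that no open path joins $A$ to $B$. By \cite[Theorem 1]{DHN}, crossing probabilities of rectangles of a given aspect ratio are bounded away from $0$ and $1$, uniformly in the size and the boundary conditions. In bounded domains, if $\dist(A,B)\ge d>0$ and $\delta$ is small, this has two standard consequences:
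\begin{itemize}
\item[(R1)] $\vartheta(A,B)\ge c(d)>0$;
\item[(R2)] $\vartheta(A,B)\to1$ as $\rho/d\to0$, uniformly over the sets $A$ covered by two discs of radius $\rho\ge\delta$.
\end{itemize}

\begin{prop}\label{prop:mix}
Consider the critical Ising model, with any real field, on a subgraph of $\Lambda$ containing $A\cup B$. For every positive function $\Phi$ of $\sigma_A$ and all $\xi,\xi'$,
\[
\av{\Phi\mid\sigma_B=\xi}\le\vartheta(A,B)^{-4}\av{\Phi\mid\sigma_B=\xi'}.
\]
Thus reweighting by $\Phi$ changes the law of $\sigma_B$ by a density between $\vartheta^4$ and $\vartheta^{-4}$.
\end{prop}

\subsubsection{The induced magnetization}\label{sub:setup}

Let $\eta\ge100\delta$, and let $Y$, $Y'$ and $I\subset I^+$ be boundary arcs of a discrete domain such that:
\begin{itemize}
\item $Y$ and $Y'$ have diameter at most $\eta$;
\item $Y$, $Y'$ and $I^+$ are at mutual distances at least $10\eta$;
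\item $\dist(I,\partial D_\delta\setminus I^+)\ge\eta$.
\end{itemize}
Form a graph $G$ by adding two vertices $y,y'$ to $\Lambda$. Across each edge of $Y$, join $y$ to the adjacent site by an edge of coupling $\beta$. Do the same for $y'$ and $Y'$.

\begin{prop}\label{prop:log}
There is an absolute constant $C$ such that, for every symmetric random field $h$ along $I$ and for $v\in\{y,y'\}$, the Ising model on $G$ satisfies
\[
\E\big[\av{\sigma_v}_h^2\big]\le\frac{C}{\log(\eta/\delta)} .
\]
\end{prop}

\subsubsection{Comparison of planar graphs}

The third ingredient is deterministic and does not use criticality. Let $G$ be any finite graph with positive couplings, drawn in a disc. A \emph{leg} is a curve from a vertex to the bounding circle that crosses neither edges nor other legs. Suppose that marked vertices $y,z_1,\dots,z_n,y'$ have legs ending in this cyclic order. The graph and these legs cut the disc into regions. The \emph{far face} is the region adjacent to the arc that runs from the leg of $y'$ to that of $y$. Vertices on its boundary are called \emph{far}.

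Write $G'\prec G$ if the marked vertices are connected in $G'$, and $G'$ is obtained from $G$ by successively deleting edges that border the current far face. Isolated vertices are ignored. Fix real fields $h_k$ at $z_k$, let $\av{\cdot}_k$ be the expectation with only $h_1,\dots,h_k$ present, and set
\[
W(G)=\Big\langle\exp\sum_{k=1}^nh_k\sigma_{z_k}\Big\rangle_0,\qquad
U(G)=\max_{k\le n}\ \max\big(|\av{\sigma_y}_k|,|\av{\sigma_{y'}}_k|\big).
\]

\begin{prop}\label{prop:planar}
For each $c_0>0$ there are $c,C>0$ with the following property. Suppose that $G'\prec G$, that $\av{\sigma_y\sigma_{y'}}_0\ge c_0$ in $G'$, and that $U:=\min(U(G),U(G'))\le c$. Then
\[
\max(U(G),U(G'))\le CU,\qquad|\log W(G)-\log W(G')|\le CU^2 .
\]
Moreover, for far vertices $v_1,\dots,v_N$ of $G$,
\[
|\av{\sigma_{v_1}\cdots\sigma_{v_N}}_n-\av{\sigma_{v_1}\cdots\sigma_{v_N}}_0|\le C(c_0,N)\,U .
\]
\end{prop}

\subsection{Proof of Theorem \ref{thm:key}}

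By continuity we may assume that $h$ is finite.

\subsubsection*{Step 1: modification near $r$ and $\ell$}
Fix a small $\rho>0$, and let $A$ be the set of sites within $\rho$ of $\{r,\ell\}$. Choose a closed arc $I\subset(r,\ell)$ containing the points of $[r,\ell]$ at distance at least $\rho/2$ from $\{r,\ell\}$. Choose a closed arc $I^+\subset(r,\ell)$ containing $I$ in its interior. Take $\eta<\rho/2$ small, and let $Y,Y'$ be short initial and final subarcs of $[r,\ell]$. The conditions of Section \ref{sub:setup} then hold for small $\delta$, and we let $G$ be the graph defined there.

Let $\tilde g,\tilde h$ be the fields $g,h$ set to zero on $A$. Then $\tilde h$ is along $I$. Write $\nu_{\tilde g+\tilde h}$ and $\nu_{\tilde g}$ for the Ising measures on $G$. Their marginals on $\Lambda$ are $\mu_{g+h}$ and $\mu_g$ reweighted by positive functions of $\sigma_A$. By Proposition \ref{prop:mix} and (R2), this changes the law of $\sigma_F$ by a factor tending uniformly to $1$ as $\rho\to0$. It therefore suffices to prove the theorem for $\nu$, with $\rho$ fixed. Constants below may depend on the arcs just chosen.

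\subsubsection*{Step 2: two crosscuts}
The set $F$ and the support of $\tilde g$ stay at positive distance from $[r,\ell]$. Separate them from $[r,\ell]$ by two disjoint crosscuts $\Gamma_1,\Gamma_2$ of $D$ with endpoints in $(\ell,r)$, with $\Gamma_1$ the nearer to $[r,\ell]$. Their lattice approximations split $\Lambda$ into $\Lambda_1$, which contains the sites along $[r_\delta,\ell_\delta]$, a middle part $\Lambda_2$, and $\Lambda_3$, which contains $F$ and the support of $\tilde g$. The density of the law of $\sigma_{\Lambda_3}$ under $\nu_{\tilde g+\tilde h}$ relative to $\nu_{\tilde g}$ is proportional to
\[
\Psi(\xi)=\nu_0\big[\Phi\mid\sigma_{\Lambda_3}=\xi\big],\qquad\Phi=\exp\sum_z\tilde h_z\sigma_z .
\]

Let $G_1$ be the subgraph of $G$ induced on $\Lambda_1\cup\{y,y'\}$. Let $G_2$ be the subgraph induced on $\Lambda_1\cup\Lambda_2\cup\{y,y'\}$, together with a pendant edge, ending at a \emph{leaf}, for each edge from $\Lambda_2$ to $\Lambda_3$. Give each site along $I$ a leg through one of its sides on $I$, and list these sites in order as $z_1,\dots,z_n$. Every lattice edge on or beyond $\Gamma_1$ is connected to $[\ell_\delta,r_\delta]$ by such edges. Hence $G_1\prec G$ and $G_1\prec G_2$. We will prove that
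\begin{equation}\label{eq:goal}
\max_\xi|\Psi(\xi)/W(G_1)-1|\to0\quad\text{in probability},
\end{equation}
which implies the theorem.

In $G_1$ we have $\av{\sigma_y\sigma_{y'}}_0\ge c_0>0$. Indeed, take small discs around interior points of $Y$ and $Y'$, and join them by a tube inside the part of $D$ between $[r,\ell]$ and $\Gamma_1$. By the crossing estimates, the free FK-Ising model on the union of the discs and the tube has, with probability at least $c_0$, an open cluster surrounding each of the two points. Contracting the squares outside $D_\delta$ to $y$ or $y'$ gives a subgraph of $G_1$, and monotonicity gives the claim.

\subsubsection*{Step 3: $U(G)\to0$ in probability}
Fix $\alpha>0$ and split $I$ into finitely many arcs of small diameter. Apply Proposition \ref{prop:mix} and (R2), with $B$ the set of sites along $Y\cup Y'$. If the arcs are small enough, then $\av{\sigma_y}_k$ and $\av{\sigma_{y'}}_k$ vary by at most $\alpha$ as $z_k$ ranges over one arc, for every field. Each truncated field is symmetric. By Proposition \ref{prop:log}, the values at one index per arc therefore tend to $0$ in probability. This proves the claim.

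\subsubsection*{Step 4: FK representation}
Let $\phi$ be the FK-Ising measure on $G_2$ with all leaves wired. A configuration $\xi$ assigns a spin to each leaf. Let $\mathcal C$ be the decreasing event that no open path joins leaves of opposite spins. The FK representation of the measure conditioned on $\xi$ is $\phi^\xi=\phi(\cdot\mid\mathcal C)$.

Let $\omega$ be the configuration of the edges of $G_2$ outside $G_1$. Let $N$ be the number of clusters of $\omega$ that join a leaf to $G_1$, and pick leaves $v_1,\dots,v_N$, one in each. Form $G^\omega$ by adding the open edges of $\omega$ to $G_1$, with infinite couplings. Then $G_1\prec G^\omega$, and the $v_i$ are far. Let $\pi^\omega_h$ and $\pi^\omega_0$ be the probabilities in $G^\omega$, with and without $\tilde h$, that $\sigma_{v_i}=\xi_{v_i}$ for all $i$. Conditioning on $\omega$ gives
\begin{equation}\label{eq:fk}
\Psi(\xi)=\phi^\xi[R_\omega],\qquad R_\omega=W(G^\omega)\,\pi_h^\omega/\pi_0^\omega .
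\end{equation}
We need three bounds, uniform in $\delta$, $\xi$ and $h$. Put $\vartheta=\vartheta(\Lambda_1,\Lambda_3)$, which is bounded below by (R1).
\begin{itemize}
\item $R_\omega\le CW(G_1)$. Indeed, $R_\omega$ and $W(G_1)$ are both averages of $\av{\Phi\mid\sigma_B}$, computed in $\Lambda_1$, where $B$ is the set of sites of $\Lambda_1$ along $\Gamma_1\cup Y\cup Y'$. Use Proposition \ref{prop:mix} and (R1).

\item $\phi^\xi(N\ge m)\le(1-\vartheta)^m$. Reveal the $\omega$-clusters of the leaves one at a time. Given any number of complete clusters, the existence of a further crossing is an increasing event. By FKG, conditioning on $\mathcal C$ lowers its probability, and by comparison of boundary conditions that probability is at most $1-\vartheta$.

\item $\phi^\xi(\pi^\omega_0<2^{-N}\alpha)\le\alpha/\vartheta$ for all $\alpha>0$. Unwiring the leaves makes $\mathcal C$ more likely, so $\pi_0^\omega\ge2^{-N}\phi(\mathcal C\mid\omega)$. Let $\mathcal C'$ be the event that no path of $\omega$ joins leaves of opposite spins. Then
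\[
\phi\big(\mathcal C\cap\{\phi(\mathcal C\mid\omega)<\alpha\}\big)\le\alpha\,\phi(\mathcal C'),
\]
while $\phi(\mathcal C)\ge\phi(\mathcal C'\cap\{N=0\})\ge\vartheta\,\phi(\mathcal C')$ by FKG.
\end{itemize}
Apply Proposition \ref{prop:planar} to $G_1\prec G$ and then to $G_1\prec G^\omega$. If $U(G)$ is small, $N<m$ and $\pi_0^\omega\ge2^{-N}\alpha$, it gives $|R_\omega/W(G_1)-1|\le C(m,\alpha)U(G)$. By \eqref{eq:fk},
\[
\max_\xi|\Psi(\xi)/W(G_1)-1|\le C(m,\alpha)U(G)+C(1-\vartheta)^m+C\alpha/\vartheta .
\]
Let $\delta\to0$, then $m\to\infty$ and $\alpha\to0$. This proves \eqref{eq:goal}.\qed

\section{Mixing in an arbitrary field}\label{sec:mix}

\begin{proof}[Proof of Proposition \ref{prop:mix}]
Let $f(\zeta,\xi)$ be the logarithm of the partition function with $\sigma_A=\zeta$ and $\sigma_B=\xi$. By FKG, the quantity
\[
f(\zeta,\xi)-f(\zeta,-)-f(-,\xi)+f(-,-)
\]
is increasing in $\zeta$ and in $\xi$. It thus lies in $[0,4J]$, where $4J$ denotes its value at $(+,+)$. It follows that the conditional laws of $\sigma_A$ given $\xi$ and given $\xi'$ have ratio at most $e^{8J}$.

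Contract each of $A$ and $B$ to a single vertex. After adding suitable fields at these two vertices, their joint law is proportional to $e^{J\sigma_A\sigma_B}$, with covariance $\tanh J$. By \eqref{eq:dss}, $J$ is at most its zero-field value $J_0$. By the Edwards--Sokal coupling, $e^{-2J_0}$ is the probability of no open path from $A$ to $B$ in the subgraph, with $A\cup B$ wired. This is at least $\vartheta(A,B)$.
\end{proof}

\section{Discrete complex analysis with a boundary field}\label{sec:log}

Here we prove Proposition \ref{prop:log}. All constants are absolute. By conditioning and continuity, we may assume that the magnitudes $|h_z|$ are deterministic and finite.

\subsection{Spin--disorder correlations}

Let $e_1,\dots,e_n$ be the edges of $I^+$ in order. In this section $z_k$ is the site along $e_k$. We call these \emph{field sites}; one site may occur several times.

Add a ghost vertex $\gh$ with spin $+1$, joined to $z_k$ across $e_k$ for each $k$. For each site $z$ along $I$, give the coupling $h_z$ to one of its ghost edges crossing $I$. Give coupling $0$ to all other ghost edges, and add an edge $\gh v$ of coupling $0$. The result is a planar graph $\hat G$. Its faces around $\gh$ are $f_0,\dots,f_n$, where the $k$-th ghost edge separates $f_{k-1}$ from $f_k$. The vertices $y,y'$ and the sites along $\partial D_\delta\setminus(Y\cup I^+\cup Y')$ are incident to $f_0$ or $f_n$.

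Let $h^k$ be the field obtained by reversing the first $k$ ghost couplings, $\av{\cdot}^k$ the corresponding expectation, and $Z(h^k)$ the partition function. Put
\[
a_k=Z(h^k)/Z(h),\qquad u_k=\av{\sigma_v}^k,\qquad m_k=\av{\sigma_{z_k}\sigma_v}_0,
\]
the last correlation being taken in zero field. Then $a_0=a_n=1$ and $u_n=-u_0$. Reversing the couplings with indices in $(j,k]$ preserves the law of $h$ and exchanges $h^j$ and $h^k$. Hence
\begin{equation}\label{eq:sym}
\E[a_j^2/a_k^2]=\E[a_k^2/a_j^2],\qquad \E[a_k^{-2}]=\E[a_k^2].
\end{equation}

Let $O$ be either $1$ or $\sigma_v-\lambda$, with $\lambda\in[-1,1]$. For a face $f$, take a dual path from $f_0$ to $f$ that does not cross $\gh v$. Let $w_f$ be the Ising weight with a coupling reversed at each crossing. For a vertex $z$ incident to $f$, set
\[
X_O(z,f)=Z(h)^{-1}\sum_\sigma\sigma_z\,O\,w_f(\sigma).
\]
Two paths differ by the edge boundary of a set of vertices containing neither $\gh$ nor $v$. Flipping the spins of this set shows that $X_O(z,f)$ is well defined up to a sign that does not depend on $O$. Extending the path to $f'$, across an edge $zz'$ of current coupling $J$, gives
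\begin{equation}\label{eq:prop}
X_O(z,f')=X_O(z,f)\cosh2J-X_O(z',f)\sinh2J .
\end{equation}
Thus $X_O(z,\cdot)^2-X_O(z',\cdot)^2$ is the same on the two sides of $zz'$. This also holds for the edge $\gh v$, since $u_n=-u_0$. So there is a function $H_O$ on vertices and faces with
\[
H_O(\gh)=0,\qquad H_O(f)-H_O(z)=X_O(z,f)^2 .
\]
This is Smirnov's function \cite{Sm,Ch}. For $z$ incident to $f_k$,
\begin{equation}\label{eq:bv}
H_O(f_k)=a_k^2(\av{O}^k)^2,\qquad H_O(z)=H_O(f_k)-a_k^2(\av{\sigma_zO}^k)^2 .
\end{equation}
We abbreviate $H=H_1$ and $H^\lambda=H_{\sigma_v-\lambda}$. Note that $H^\lambda\ge-4$ at $y$ and $y'$.

\subsection{Local estimates}

Write $\Delta\psi(z)=\sum_{z'\sim z}(\psi(z')-\psi(z))$, the sum being over the edges of $G$ at $z$. We first recall why $H_O$ is superharmonic. Let $z$ be a site with zero field, and let $z^1,\dots,z^d$, $d\le4$, be its neighbours in cyclic order, with multiplicity. Reverse these $d$ edges in turn, and let $X_0,\dots,X_d$ be the successive values of $X_O(z,\cdot)$. Flipping $\sigma_z$ shows that $X_d=-X_0$. Since $\sinh2\beta=1$ and $\cosh 2\beta=\sqrt2$, \eqref{eq:prop} gives
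\begin{equation}\label{eq:grad}
H_O(z^j)-H_O(z)=2\sqrt2X_{j-1}X_j-X_{j-1}^2-X_j^2 .
\end{equation}
Antiperiodic sequences satisfy $\sum_{j=1}^d X_{j-1}X_j\le\cos(\pi/d)\sum_{j=1}^d X_j^2$. Hence
\begin{equation}\label{eq:super}
\Delta H_O(z)\le-2\big(1-\sqrt2\cos(\pi/d)\big)\sum_{j=1}^dX_j^2\le0 .
\end{equation}

\begin{lem}\label{lem:harnack}
We have $H\ge0$. If $z$ is a site with zero field and $f$ is incident to $z$, then $H(f)\le CH(z)$. If $f,f'$ are separated by an edge of coupling $0$ or $\beta$, then $H(f')\le CH(f)$.
\end{lem}

\begin{proof}
By \eqref{eq:bv}, $H\ge0$ at $y,y'$ and at the field sites. The first claim follows from \eqref{eq:super} and the minimum principle.

By \eqref{eq:grad} we then have $X_{j-1}^2+X_j^2-2\sqrt2X_{j-1}X_j\le H(z)$ for all $j$. For some $j$ we have $X_{j-1}X_j\le0$, and so $X_{j-1}^2+X_j^2\le H(z)$. The inequalities for the other indices then bound all the $X_j^2$ by $CH(z)$, one after another. This is the second claim.

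Finally, $H\ge0$ implies that $H(z)$, $X_1(z,f)^2$ and $X_1(z',f)^2$ are at most $H(f)$. The third claim follows from \eqref{eq:prop}.
\end{proof}

At a site with a strong field, $H$ can be much smaller than nearby, so we modify it. For each field site $z$, choose an index $k$ with $z_k=z$ and put $K_O(z)=H_O(f_k)$. At all other vertices of $G$ put $K_O=H_O$. As before, write $K$ and $K^\lambda$.

\begin{lem}\label{lem:local}
If $z$ is a site within graph distance $2$ of $z_k$ in $\Lambda$, then
\begin{gather*}
c\,a_k^2\le K(z)\le Ca_k^2,\\
c\,a_k^2(u_k-\lambda)^2-Ca_k^2m_k^2\le K^\lambda(z)\le Ca_k^2\big((u_k-\lambda)^2+m_k^2\big).
\end{gather*}
\end{lem}

\begin{proof}
Each site has at most four edges in $\hat G$, and at most one of them has a coupling other than $0$ or $\beta$. So any two faces around a site can be joined without crossing that edge. Consequently, every face $f$ incident to a site within distance $2$ of $z_k$ is reached from $f_k$ by crossing boundedly many nearby edges of coupling $0$ or $\beta$. As $H(f_k)=a_k^2$, the first line follows from Lemma \ref{lem:harnack}.

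It also follows that, at these faces, $X_O=\pm a_k\av{\Phi O}^k$. Here $\Phi$ does not depend on $O$, satisfies $|\Phi|\le C$, and depends only on spins within a bounded graph distance of $z_k$. The functions $C\sum_{z'}\sigma_{z'}\pm\Phi$, with the sum over these spins, are increasing. By FKG, \eqref{eq:dss} and Griffiths' inequality,
\[
|\av{\Phi;\sigma_v}^k|\le C\sum_{z'}\av{\sigma_{z'};\sigma_v}^k\le C\sum_{z'}\av{\sigma_{z'}\sigma_v}_0\le Cm_k .
\]
Therefore $X_{\sigma_v-\lambda}=(u_k-\lambda)X_1+O(a_km_k)$ and $X_1=O(a_k)$. Now $K_O(z)$ is a signed sum of boundedly many such squares $X_O^2$, along a path from $\gh$. Hence
\[
K^\lambda(z)=(u_k-\lambda)^2K(z)+O\big(a_k^2m_k(|u_k-\lambda|+m_k)\big),
\]
and the second line follows from the first.
\end{proof}

\subsection{An upper bound on the energy}

Let $\mathcal P$ be the set of pairs $i=(z,k)$ such that $z$ is a site equal or adjacent to $z_k$. For such a pair write $z(i)=z$, and write $a_i,u_i,m_i$ for $a_k,u_k,m_k$. Each $z$ and each $k$ occurs in boundedly many pairs. For a constant $\kappa\ge1$, define at every site
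\[
\mathcal L\psi(z)=-\Delta\psi(z)+\kappa\,\#\{i:z(i)=z\}\,\psi(z).
\]
If $\kappa$ is large enough, then
\begin{equation}\label{eq:supersol}
\mathcal LK(z)\ge\sum_{i:\,z(i)=z}a_i^2,\qquad
\mathcal LK^\lambda(z)\ge\sum_{i:\,z(i)=z}a_i^2\big((u_i-\lambda)^2-Cm_i^2\big).
\end{equation}
When the sums are empty, this is \eqref{eq:super}. Otherwise it follows from Lemma \ref{lem:local}, applied to $z$ and its neighbours. We fix such a $\kappa$. The operator $\mathcal L$ does not depend on $h$.

Let $\Gr$ be the Green function of $\mathcal L$ with zero boundary values at $y,y'$. It is symmetric and nonnegative. Let $\varphi$ solve $\mathcal L\varphi=0$ with $\varphi(y)=\varphi(y')=1$. Thus $\varphi(z)$ is the probability that the associated killed random walk reaches $\{y,y'\}$. Put $\Gr_{ij}=\Gr(z(i),z(j))$ and $\varphi_i=\varphi(z(i))$. Sums over $i,j$ below run over $\mathcal P$.

The first inequality in \eqref{eq:supersol} gives
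\begin{equation}\label{eq:first}
\sum_j\Gr(z,z(j))a_j^2\le K(z),\qquad\text{and so}\qquad\sum_j\Gr_{ij}a_j^2\le Ca_i^2 .
\end{equation}
In the second take $\lambda=u_i$. Then $K^\lambda(z(i))\le Ca_i^2m_i^2$, and $K^\lambda\geq-4$ at $y,y'$. Hence
\begin{equation}\label{eq:second}
\sum_j\Gr_{ij}a_j^2(u_j-u_i)^2\le Ca_i^2m_i^2+4\varphi_i+C\sum_j\Gr_{ij}a_j^2m_j^2 .
\end{equation}

\begin{lem}\label{lem:cap}
For every field, $\sum_im_i^2$, $\sum_i\varphi_ia_i^2$ and $\sum_i\varphi_i$ are at most $C$.
\end{lem}

\begin{proof}
Pick points $p\in Y$ and $p'\in Y'$. Let $\zeta$ be the function of the distance to $\{p,p'\}$ that equals $0$ up to $3\eta/2$, equals $1$ from $2\eta$ on, and is linear in between. Set $\zeta(y)=\zeta(y')=0$. Its Dirichlet energy is at most $C$.

For the first sum, take $h=0$ and $P=2+H^0$. By \eqref{eq:bv} and \eqref{eq:super}, $P$ is superharmonic at all sites and $P\ge1$. Also $P(z_k)\le2$, and $-\Delta P(z_k)\ge(2-\sqrt2)m_k^2$ because $z_k$ has degree at most $3$ in $G$. Sum over the edges the elementary inequality $(P-P')(\zeta^2/P-\zeta'^2/P')\le(\zeta-\zeta')^2$. This gives $\sum_z\zeta^2(-\Delta P)/P\le C$, and the first bound follows.

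For the second, let $T$ be the set of sites along $\partial D_\delta$ whose distance to $\{p,p'\}$ lies in $[2\eta,5\eta]$. By \eqref{eq:bv}, $K\le1$ on $T$. Let $\varphi_T$ be the probability that the killed walk hits $T$ before $\{y,y'\}$. A walk from $z(i)$ to $y$ must first come within $7\eta/2$ of $p$. From there it is a simple random walk until it meets the boundary. With probability at least $c$, a simple random walk makes a loop around $p$ between the radii $3\eta$ and $4\eta$, and such a loop crosses $\partial D_\delta$. The same holds for $y'$, so $\varphi_i\le C\varphi_T(z(i))$.

The function $e=\mathcal L\varphi_T$ is nonnegative and supported on $T$. Its sum is the minimum of $\sum_z\psi\,\mathcal L\psi$ over functions equal to $1$ on $T$ and $0$ at $y,y'$. Cutting $\zeta$ off linearly between $5\eta$ and $6\eta$ shows that this is at most $C$. By \eqref{eq:first},
\[
\sum_i\varphi_T(z(i))a_i^2=\sum_{z\in T}e(z)\sum_i\Gr(z,z(i))a_i^2\le C .
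\]
This proves the second bound. The third is its case $h=0$.
\end{proof}

Divide \eqref{eq:second} by $a_i^2$, sum over $i$ and take expectations. On the left, use the symmetry of $\Gr$ and $a_j^2/a_i^2+a_i^2/a_j^2\ge2$. On the right, $m$, $\varphi$ and $\Gr$ are deterministic, so \eqref{eq:sym} turns the sum into
\[
C\sum_im_i^2+4\,\E\sum_i\varphi_ia_i^2+C\sum_jm_j^2\,\E\Big[a_j^{-2}\sum_i\Gr_{ij}a_i^2\Big].
\]
This is bounded, by \eqref{eq:first} and Lemma \ref{lem:cap}. We have proved
\begin{equation}\label{eq:energy}
\sum_{i,j}\Gr_{ij}\,\E\big[(u_i-u_j)^2\big]\le C .
\end{equation}

\subsection{The cost of a jump}

The next lemma is a length--area argument of Courant--Lebesgue type.

\begin{lem}\label{lem:jump}
Let $\chi_1,\dots,\chi_n\in\{\pm1\}$ equal $1$ on the edges before $I$ and $-1$ on the edges after $I$. Write $\chi_i=\chi_k$ for $i=(z,k)$. Then
\[
\sum_{i,j}\Gr_{ij}(\chi_i-\chi_j)^2\ge c\log(\eta/\delta)-C .
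\]
\end{lem}

\begin{proof}
Let $\psi=\kappa\sum_j\Gr(\cdot,z(j))\chi_j$ and
\[
\mathcal E=\sum_{zz'\in G}(\psi(z)-\psi(z'))^2+\kappa\sum_i(\psi(z(i))-\chi_i)^2 .
\]
Summation by parts and the identity $\varphi_i+\kappa\sum_j\Gr_{ij}=1$ give
\[
\mathcal E=\kappa\sum_i\chi_i^2-\kappa^2\sum_{i,j}\Gr_{ij}\chi_i\chi_j=\kappa\sum_i\varphi_i+\frac{\kappa^2}2\sum_{i,j}\Gr_{ij}(\chi_i-\chi_j)^2 .
\]
By Lemma \ref{lem:cap}, it suffices to prove $\mathcal E\ge\sum_s(8s+4)^{-1}$, where $s$ runs over the integers with $1\le s+1\le\eta/(2\delta)$. Suppose that this fails.

Let $x$ be a lattice vertex of $I$. The squares whose centres are at $\ell^\infty$-distance $(s+\frac12)\delta$ from $x$ form a circuit with $8s+4$ steps. It crosses $\partial D_\delta$ only on $I^+$. To a step between sites assign the increment of $\psi$, and to a step across $e_k$ assign $\psi(z_k)-\chi_k$. The circuits have disjoint steps. So, by Cauchy--Schwarz, the absolute values of these increments sum to less than $1$ on one of them.

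The part of $I^+$ before $x$ crosses this circuit an odd number of times. All crossings of $\partial D_\delta$ are paired by the pieces of the circuit inside $D_\delta$. Hence one piece joins an edge $e_k$ before $x$ to an edge $e_{k'}$ after $x$. For this piece $\chi_k=\chi_{k'}$, and $\psi$ has that same sign at all its sites.

The intervals $[k,k']$ obtained from consecutive vertices $x$ intersect. Keep the intervals that are maximal for inclusion, in increasing order. Two successive ones overlap without being nested. By planarity their pieces share a site, so they have the same sign. But the first piece starts before $I$ and the last ends after $I$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:log}]
Expand $u_0=\sum_S\hat u(S)\prod_{k\in S}\varepsilon_k$ in the signs $\varepsilon_k$ of the nonzero ghost couplings. Since $u_0$ is an odd function of $h$, only sets $S$ of odd size occur. The coefficients of $u_k$ are $\hat u(S)\chi_k^S$, where $\chi^S_k=(-1)^{|S\cap[1,k]|}$, and Lemma \ref{lem:jump} applies to $\chi^S$. By \eqref{eq:energy} and Parseval's identity,
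\[
C\ge\sum_S\hat u(S)^2\sum_{i,j}\Gr_{ij}(\chi^S_i-\chi^S_j)^2\ge\big(c\log(\eta/\delta)-C\big)\,\E[u_0^2].
\]
As $|u_0|\le1$, the proposition follows.
\end{proof}

\section{Comparison of planar graphs}\label{sec:planar}

Here we prove Proposition \ref{prop:planar}. By continuity we may take all couplings finite. Components without marked vertices play no role and are discarded, so all covariances of two spins are strictly positive.

Extend $\av{\cdot}_k$ to real times $t\in[0,n]$ by moving the field at $z_k$ linearly from $0$ to $h_k$ during $[k-1,k]$. Inside brackets we write $w$ for $\sigma_w$. Put $u^w=\av{w}_t$ and $U_w=\max_t|u^w|$. As $u^w$ is monotone on each interval $[k-1,k]$, we have $U(G)=\max(U_y,U_{y'})$.

\subsection{A positivity property}

Say that vertices are \emph{in order} if they can be given legs ending in that order on the arc from the last vertex with a field to the first. Repetitions are allowed, and the sequence may begin with the last vertex with a field.

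In zero field, the correlation of an even number of spins, listed cyclically around a face of a planar graph, is the Pfaffian of their pair correlations \cite{GBK}. By analyticity this holds for couplings of either sign. Represent the fields by a ghost vertex attached along the legs. Correlations of vertices in order are then Pfaffians of one- and two-point functions. In particular, for vertices $1,2,3,4$ in order,
\begin{equation}\label{eq:pf}
\begin{aligned}
\av{123}&=u^1\av{23}-u^2\av{13}+u^3\av{12},\\
\av{1234}&=\av{12}\av{34}-\av{13}\av{24}+\av{14}\av{23}.
\end{aligned}
\end{equation}
The first identity can be rewritten in two ways:
\begin{equation}\label{eq:pf2}
\av{1;23}=u^3\av{1;2}-u^2\av{1;3},\qquad\av{3;12}=u^1\av{2;3}-u^2\av{1;3}.
\end{equation}

In zero field, the following lemma is a case of the total positivity proved by Lis \cite{Li}. We need it for fields of both signs.

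\begin{lem}\label{lem:tp}
For vertices $1,2,3,4$ in order, $\av{1;4}\av{2;3}\ge\av{1;3}\av{2;4}$.
\end{lem}

\begin{proof}
As in \cite{Le}, take two independent copies $\sigma,\sigma'$ and put $\sigma^\pm=(\sigma\pm\sigma')/2$. Expanding the product gives
\begin{align*}
8\av{\sigma_1^-\sigma_2^+\sigma_3^+\sigma_4^-}={}&\av{1234}-\av{12}\av{34}-\av{13}\av{24}+\av{14}\av{23}\\
&-u^1\av{234}+u^2\av{134}+u^3\av{124}-u^4\av{123}.
\end{align*}
By \eqref{eq:pf}, the right side equals $2(\av{1;4}\av{2;3}-\av{1;3}\av{2;4})$.

Condition on the set $S$ where $\sigma\ne\sigma'$. Then $\sigma^-$ on $S$ and $\sigma^+$ off $S$ are independent Ising models with doubled couplings, and only the second has a field. The conditional mean of $\sigma_1^-\sigma_4^-$ is nonnegative, and it vanishes unless a path in $S$ joins $1$ to $4$. Such a path separates $2$ and $3$ from all vertices with a field. In that case the conditional mean of $\sigma_2^+\sigma_3^+$ is nonnegative too.
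\end{proof}

\subsection{Switching on the field}

We repeatedly use Abel's inequality: if $s$ is monotone with values in $[0,M]$, then $|\int s\,df|\le M(\max f-\min f)$.

\begin{lem}\label{lem:path}
Let $y',w',w,y$ be in order. Then $du^{w'}=s\,du^w$ for a nondecreasing step function $s$ of $t$, with
\begin{equation}\label{eq:slope}
\frac{\av{yw'}_0}{\av{yw}_0}\le s\le\frac{\av{y';w'}_n}{\av{y';w}_n}.
\end{equation}
Moreover,
\begin{equation}\label{eq:area}
d\av{w'w}=u^wdu^{w'}-u^{w'}du^w,\qquad d\av{w';w}=-2u^{w'}du^w,
\end{equation}
and $\int_0^tu^{w'}du^w$ and $\int_0^tu^wdu^{w'}$ are at most $3U_wU_{w'}$ in absolute value.
\end{lem}

\begin{proof}
During $[k-1,k]$ we have $s=\av{z_k;w'}/\av{z_k;w}$. This is a ratio of differences between conditional means given $\sigma_{z_k}=\pm1$. It does not depend on the field at $z_k$, so it can be evaluated at time $k-1$ or at time $k$. Lemma \ref{lem:tp} at time $k$, for $z_k,z_{k+1},w',w$, shows that $s$ is nondecreasing. The same lemma for $y,z_1,w',w$ at time $0$, and for $z_n,y',w',w$ at time $n$, gives \eqref{eq:slope}. Equation \eqref{eq:area} follows from \eqref{eq:pf2} for $z_k,w',w$.

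For the last claim we may assume $U_w>0$. Put $M=U_{w'}/U_w$. On the initial interval where $s\le M$, write $u^{w'}du^w=d(u^wu^{w'})-\frac12s\,d(u^w)^2$. Afterwards, write $u^{w'}du^w=\frac12s^{-1}d(u^{w'})^2$. Abel's inequality bounds the first integral by $2U_wU_{w'}$, and integration by parts bounds the second.
\end{proof}

\subsection{Proof of Proposition \ref{prop:planar}}

First fix one graph in which $\av{yy'}_0\ge c_0$ and $U=\max(U_y,U_{y'})$ is small. Constants depend on $c_0$ only. By Lemma \ref{lem:path}, $\av{y;y'}_n\ge c_0/2$.

For a far vertex $v$, put $p_v=\av{yv}_0$ and $q_v=\av{y'v}_0$. Apply \eqref{eq:slope} to the pairs $(v,y)$ and $(y',v)$, and use \eqref{eq:dss}. The monotone ratios $du^v/du^y$ and $du^v/du^{y'}$ are at most $2q_v/c_0$ and $p_v/c_0$ respectively. By Abel's inequality and Lemma \ref{lem:path},
\begin{equation}\label{eq:Uv}
\begin{gathered}
U_v\le CU\min(p_v,q_v),\\
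\av{y;v}_t=p_v(1+O(U^2)),\qquad\av{y';v}_t=q_v(1+O(U^2)).
\end{gathered}
\end{equation}
In particular, the field changes the one- and two-point functions of far vertices by $O(U)$. By the Pfaffian formula, it changes their $N$-point functions by at most $C(c_0,N)U$.

Now let $v'v$ be an edge of coupling $J$ bordering the far face, with $y',v',v,y$ in order. By \eqref{eq:pf},
\[
Q:=\partial_J\av{yy'}_0=p_vq_{v'}-p_{v'}q_v\ge0 .
\]
We claim that, for all $t$,
\begin{equation}\label{eq:diff}
|\partial_Ju^y|+|\partial_Ju^{y'}|\le CUQ,\qquad|\partial_J\log W|\le CU^2Q .
\end{equation}
Write $du^{v'}=s\,du^v$, and let $s_-$ and $s_-+\Omega$ be the two bounds in \eqref{eq:slope}. Put $\tau=\sigma_{v'}-s_-\sigma_v$. Then
\[
\av{y\tau}_0=0,\qquad\av{y'\tau}_0=Q/p_v,\qquad\av{y';\tau}_n=\Omega\av{y';v}_n .
\]
Also $d\av\tau=(s-s_-)du^v$, where $s-s_-$ is monotone with values in $[0,\Omega]$. By Abel's inequality and Lemma \ref{lem:path},
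\[
\av\tau_t=O(\Omega U_v),\qquad\int_0^tu^w\,d\av\tau=O(\Omega U_vU_w)\quad\text{for }w\in\{y,y',v\}.
\]
By \eqref{eq:area}, $d\av{y';\tau}=-2u^{y'}d\av\tau$ and $d\av{y;\tau}=-2\av\tau\,du^y$. Integrating, by parts in the second case, we get
\[
\av{y';\tau}_t=Q/p_v+O(\Omega UU_v),\qquad\av{y;\tau}_t=O(\Omega UU_v).
\]
By \eqref{eq:Uv}, the first relation at $t=n$ reads $\Omega q_v(1+O(U^2))=Q/p_v$. Hence
\begin{equation}\label{eq:Om}
\Omega\,p_vq_v\le2Q .
\end{equation}
Finally, \eqref{eq:pf2} and \eqref{eq:area} give
\begin{align*}
\partial_Ju^{y'}&=u^v\av{y';\tau}-\av\tau\av{y';v}=O\big(U_vQ/p_v+\Omega UU_v^2+\Omega U_vq_v\big),\\
\partial_Ju^{y}&=\av\tau\av{y;v}-u^v\av{y;\tau}=O\big(\Omega U_vp_v+\Omega UU_v^2\big),\\
\partial_J\log W&=\av{v'v}_n-\av{v'v}_0=\int_0^n\big(u^vd\av\tau-\av\tau\,du^v\big)=O(\Omega U_v^2).
\end{align*}
With \eqref{eq:Uv} and \eqref{eq:Om}, this proves \eqref{eq:diff}.

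Pass from $G$ to $G'$ by lowering the couplings of the deleted edges to $0$, one after another. Along this path $\av{yy'}_0$ is monotone and stays in $[c_0,1]$. The quantity $U$ is a maximum of finitely many smooth functions. As long as it is small, \eqref{eq:diff} gives
\[
|dU|\le CU\,|d\av{yy'}_0|,\qquad|d\log W|\le CU^2\,|d\av{yy'}_0| .
\]
Start from the end of the path where $U\le c$. If $c$ is small enough, Gr\"onwall's inequality shows that $U$ stays small and grows by at most a factor $e^C$. All the assertions follow.\qed

\section*{Appendix A: Control of the end of the interface}

We use the spin crossing formula (\cite{Iz1}; \cite[Theorem 1.1]{PW} with $N=2$). Let discrete rectangles converge to a Jordan rectangle, with $+$ boundary conditions on two opposite \emph{ends} and $-$ on the two \emph{sides}. The probability of a $+$ path between the ends converges to
\[
\frac{f(\chi)}{f(\chi)+f(1-\chi)},\qquad f(\chi)=\chi^{5/3}\,{}_2F_1\big(\tfrac43,-\tfrac13;\tfrac83;\chi\big).
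\]
Here $\chi$ is the cross-ratio, which is $O(e^{-\pi L})$ when the extremal distance between the ends is $L$. By duality and spin-flip symmetry, the limit is the same whether or not paths may take diagonal steps.

\begin{proof}[Proof of Lemma \ref{lem:end}]
Map the upper half-plane conformally onto $D$, sending $(0,1,\infty)$ to $(r,\ell,b)$. Fix $\rho$ so that the images of half-discs of radius $\rho$ centred on $[0,1]$ have diameter less than $\alpha/2$. For small $\lambda$ and $x\in\lambda\mathbb Z\cap[0,1]$, let $Q_x\subset D_\delta$ approximate the image of the half-annulus $\{2\lambda<|z-x|<\rho\}$. Its ends are lattice crosscuts and its sides lie on $\partial D_\delta$.

If $\epsilon$ is small in terms of $\lambda$, then $\gamma^\epsilon_\delta$ ends in one of the inner half-discs, having crossed the corresponding $Q_x$. If the remainder has diameter more than $\alpha$, then $\gamma_\delta$ crosses $Q_x$ twice. We bound the probability of a double crossing.

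Consider the sites that border one crossing on the side facing the other. They form a path of constant spin between the ends, with diagonal steps allowed. Suppose that this spin is $+$; the other case is symmetric. Let $A$ be the set of sites of $Q_x$ along $\partial D_\delta\setminus[\ell_\delta,b_\delta]$. The nearest-neighbour $+$ clusters in $Q_x$ that meet the path stay between the two crossings. A $+$ site there can be along an edge of $\partial D_\delta$ only if that edge belongs to $\gamma_\delta$, and hence to the minus arc. So these clusters avoid $A$.

Reveal the spins outside $Q_x$ and in $A$. Reveal also the $+$ clusters in $Q_x$ that meet $A$, together with their neighbours. The path lies in the unrevealed set. That set does not meet the support of $h$, and it has $-$ boundary conditions except at the ends of $Q_x$. By monotonicity, its law is dominated by the one in the crossing formula.

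Thus, uniformly in $h$, the limsup of the probability of a double crossing of $Q_x$ is at most $C(\lambda/\rho)^{5/3}$. The sum over $x$ is $O(\lambda^{2/3}\rho^{-5/3})$, which tends to $0$ with $\lambda$.
\end{proof}

\section*{Appendix B: Lower bounds on the induced magnetization}

In the setting of Section \ref{sub:setup}, let $D_\delta$ be the unit square, with $1/\delta$ a multiple of $200$. Let $I^+$ and $I$ be the middle half and the middle quarter of the bottom side. Let $Y,Y'$ have length $\eta=1/100$ and be centred on the vertical sides.

\begin{prop}
Let the fields along $I$ be independent and uniform on $\{-t,t\}$, and put $L=\log(1/\delta)$. The following hold for small $\delta$.
\begin{enumerate}
\item If $t^2=c_1/L$, with $c_1$ a small absolute constant, then $\E[\av{\sigma_v}_h^2]\ge c/L$.
\item If $t\in(0,\infty)$ is fixed, then $\E[\av{\sigma_v}_h^2]\ge c(t)/L^6$.
\end{enumerate}
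\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:log}. The faces of $\hat G$ other than $f_0,\dots,f_n$ are squares, or triangles at $y$ and $y'$. An odd number of the couplings around such a face $f$ are reversed in $w_f$. Hence \eqref{eq:prop} gives, just as in \eqref{eq:super},
\[
\sum_{f'\sim f}\big(H_O(f')-H_O(f)\big)\ge2\big(1-\sqrt2\cos(\pi/d)\big)\sum_{z\in f}X_O(z,f)^2,
\]
where $d$ is the degree of $f$. So $H_O$ is subharmonic for the following walk. It moves to adjacent faces with weight $1$, and from a triangle to its apex $y$ or $y'$ with weight $2-\sqrt2$. It stops at $y$, $y'$ and the $f_j$.

Let $e_k\subset I$, and start the walk at the square $f$ above $f_k$. By standard random walk estimates, it stops at $f_j$, $0<j<n$, with probability at most $C(1+|j-k|)^{-2}$. It stops elsewhere with probability at most $C\delta$, and at $v$ with probability at least $c\delta$. Take $\lambda=u_k$ and put $c_k=\av{\sigma_{z_k};\sigma_v}^k$. By \eqref{eq:bv},
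\[
H^\lambda(f)\ge H^\lambda(z_k)=-a_k^2c_k^2,\qquad H^\lambda(v)\le-1+u_0^2+u_k^2,
\]
and $H^\lambda\le2(u_0^2+u_k^2)$ at $f_0,f_n,y,y'$. Therefore
\[
a_k^2c_k^2\ge c\delta-C\delta(u_0^2+u_k^2)-CA_k\Xi_k,
\]
where
\[
A_k=\max_{R\ge0}\frac1{2R+1}\sum_{|j-k|\le R}a_j^2,\qquad
\Xi_k=\sum_{1\le2^s\le2n}2^{-s}\max_{|j-k|\le2^s}(u_j-u_k)^2 .
\]

In the square we have $\varphi_i\ge c\delta$, so $\delta\sum_ja_j^2\le C$ by Lemma \ref{lem:cap}. By the Hardy--Littlewood maximal inequality, $a_k^2\le A_k\le C$ for at least half of the indices $k$ in $I$. Also $u_0,u_k\to0$ in $L^2$, by Proposition \ref{prop:log}. Let $k$ be uniform among the indices in $I$, and include it in $\E$. Markov's inequality then gives an absolute constant $c_*>0$ such that
\begin{equation}\tag{B.1}\label{eq:B}
\E\,\Xi_k\le c_*\delta\quad\Longrightarrow\quad\E\,c_k\ge c\sqrt\delta .
\end{equation}

Let $d_k$ be half the increase of $u_0$ when the field at $z_k$ goes from $-t$ to $t$, so that $\hat u(\{k\})$ is the mean of $d_k$. The covariance $\av{\sigma_{z_k};\sigma_v}$ varies by at most a factor $e^{4t}$ over this range. With $S=\sqrt\delta\sum_j\hat u(\{j\})$, we get
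\[
S\ge c\,te^{-4t}\,\delta^{-1/2}\,\E\,c_k,\qquad\E[u_0^2]\ge\sum_j\hat u(\{j\})^2\ge cS^2 .
\]
Moreover $0\le d_k\le tm_k\le Ct\sqrt\delta$. The middle inequality is \eqref{eq:dss}. For the last, \eqref{eq:bv} and \eqref{eq:super} in zero field bound $m_k^2=-H^0(z_k)$ by the probability that a walk killed at a positive rate along the bottom side reaches $\{y,y'\}$.

(1) Given the signs with indices outside $(j,j']$, the difference $u_{j'}-u_j$ is centered. The bounded differences inequality gives $\E(u_{j'}-u_j)^4\le C(t^2\delta|j'-j|)^2$. By Kolmogorov's chaining, each term of $\Xi_k$ has mean at most $Ct^2\delta$. So $\E\,\Xi_k\le Cc_1\delta$, and \eqref{eq:B} gives $S\ge ct$.

(2) Constants now depend on $t$. By Parseval's identity,
\[
\E(u_{j'}-u_j)^2\le4\sum_{j<l\le j'}\E\,d_l^2\le C\sqrt\delta\sum_{j<l\le j'}\hat u(\{l\}).
\]
The Rademacher--Menshov chaining bounds the maximum in $\Xi_k$ at the cost of a factor $CL^2$. Averaging over $k$ and summing over scales gives $\E\,\Xi_k\le CL^3S\delta$. Either this bound exceeds $c_*\delta$, and $S\ge cL^{-3}$, or \eqref{eq:B} applies, and $S\ge c$.
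\end{proof}

\end{document}
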